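\documentclass[a4paper,12pt]{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\mt}{\mu^{\mathrm{tot}}}

\begin{document}

\title[$\mu$-constant strata without normal forms]{Superisolated singularities and $\mu$-constant strata without normal forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold asked which $\mu$-constant strata admit a polynomial normal form. We show that in every corank at least three there are strata which admit none, even up to stable equivalence, and even if one allows countably many normal forms depending holomorphically on the parameters. More generally, every irreducible variety defined over $\overline{\Q}$ is stably birational to a smooth $\mu$-constant stratum of surface singularities.
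\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic function germ with an isolated critical point at the origin of $\C^n$. Its \emph{$\mu$-constant stratum} consists of the germs that can be joined to $f$ by a path along which the Milnor number does not change. Arnold's classification \cite{Ar} describes such strata by \emph{normal forms}, like $x^3+y^7+axy^5$ or $x^p+y^q+z^r+axyz$. These are families, parametrized by a vector space, in which each right equivalence class of the stratum occurs a finite and non-zero number of times (see Definition \ref{def-nf}). All the strata in his lists turned out to have a normal form that depends polynomially on the parameters. Arnold stressed that this is not at all clear in advance, and he asked how far it extends, the question being understood up to stable equivalence\footnote{That is, up to adding squares of new variables.} (see \cite{Ar} and \cite[\S 15.0]{AGV}).

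On the positive side, B\"ohm, Marais and Pfister \cite{BMP} constructed normal forms for germs of corank at most two with a non-degenerate Newton boundary. On the negative side, Wahl and Vassiliev found a stratum of plane curve singularities with no \emph{affine} normal form, that is, none of degree one in the parameters (see \cite[\S 15.0]{AGV}). Later, Luengo \cite{Lu} introduced superisolated singularities and used them to prove that a $\mu$-constant stratum can be singular. Neither phenomenon by itself excludes a polynomial normal form, and still less a finite list of them. As far as we know, no stratum was known to lack one.

In this paper, we show that such strata exist in every corank $c\geq 3$ (see Theorem \ref{mt2}). The failure takes two forms. Some strata have no normal form at all, not even of class $C^\infty$. Others cannot be covered by countably many holomorphic families parametrized by vector spaces, so that it does not help to cut them into pieces. For $c=3$, a stratum of the second kind can be chosen smooth and irreducible. A concrete stratum of the second kind is that of a superisolated singularity whose tangent cone is an irreducible curve of degree $18$ with $112$ nodes; its Milnor number is $5025$. There are also examples of multiplicity three (see Theorem \ref{mt3}).

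Theorem \ref{mt2} comes from a universality statement for the global geometry of strata (see Theorem \ref{mt1}). Its main consequence is that, in each corank $c\geq3$, the stable birational types of the irreducible components of strata are exactly those of the irreducible varieties defined over $\overline{\Q}$ (see Corollary \ref{cor}).

The proofs rest on four propositions. The first two produce open subsets of strata from families of projective hypersurfaces, and entire strata from line arrangements (see Propositions \ref{p-cone} and \ref{p-arr}). The other two increase the corank and the number of variables (see Propositions \ref{p-up} and \ref{p-stab}). Passing from projective curves to $\mu$-constant strata is Luengo's idea. To control the tangent cone along a $\mu$-constant path, we read a global invariant off the lowest factor of the monodromy zeta-function and then apply the non-splitting theorem. This technique is taken from Eyral and Oka \cite{EO} and from Eyral, Ishikawa and Oka \cite{EIO}, who use it for $\mu^*$-constant paths and for paths inside a fixed class of weighted-L\^e-Yomdin polynomials, respectively. The equimultiplicity theorem of Fern\'andez de Bobadilla and Pe\l ka \cite{FP} lets us apply it to arbitrary paths. Finally, we use Mn\"ev's universality theorem \cite{Mn,La} as a source of moduli, as Vakil did in \cite{Va}.

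\section{Setting and preliminary observations}

Varieties are reduced, but they may be reducible. The words ``open'' and ``closed'' refer to the Zariski topology. For a constructible subset they can be tested in the classical topology, and we shall do so without comment.

\subsection{Strata and normal forms}
Let $\m$ be the maximal ideal of $\C\{x_1,\ldots,x_n\}$. For $\mu\geq1$, put $J^n_\mu:=\m^2/\m^{\mu+2}$. A germ with Milnor number $\mu$ is $(\mu+1)$-determined, so we identify it with its class in $J^n_\mu$. Jets of higher order would only multiply everything below by an affine space. By semicontinuity, the jets with Milnor number at most $\mu$ form an open subset of $J^n_\mu$, and those with Milnor number $\mu$ form a locally closed subset
\[
\Sigma^n_\mu\subseteq J^n_\mu .
\]
A \emph{stratum} is a connected component of $\Sigma^n_\mu$. The right and contact groups are connected, so each of their orbits in $\Sigma^n_\mu$ lies in a stratum. For these facts, and for the splitting lemma used below, see \cite[Chap.~I, \S 2]{GLS}.

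The \emph{corank} of a germ $f$ is that of its Hessian matrix at the origin. We write $\ini(f)$ for the initial homogeneous form of $f$. If $f$ is a germ in $c$ variables and $n\geq c$, we put
\[
f^{[n]}:=f+x_{c+1}^2+\cdots+x_n^2 .
\]

\begin{definition}\label{def-nf}
A \emph{normal form} for a stratum $K\subseteq\Sigma^n_\mu$ is a $C^\infty$ map $\Phi\colon B\to J^n_\mu$, where $B$ is a finite-dimensional real vector space, such that:
\begin{enumerate}
\item $\Phi(B)$ meets every right orbit in $K$;
\item the preimage of each of these orbits is finite;
\item $\Phi$ maps a classically open and dense subset of $B$ into $K$.
\end{enumerate}
We say that $K$ is \emph{holomorphically covered} if there are countably many holomorphic maps $\Phi_i\colon\C^{m_i}\to J^n_\mu$, each satisfying (3), whose images together meet every contact orbit in $K$.
\end{definition}

In \cite[\S 15.0]{AGV}, the map $\Phi$ takes its values in the space of polynomials, and the exceptional set in (3) is required to lie in a hypersurface. Passing to jets, a normal form in that sense gives one in ours. A stratum with a polynomial normal form is holomorphically covered.

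\subsection{Elementary morphisms}
We call a morphism of varieties $\theta\colon Z\to Y$ \emph{elementary} if its fibres are non-empty and irreducible and if, for some $N$, the variety $Z$ is covered by open sets that are isomorphic over $Y$ to open subsets of $Y\times\C^N$.

Such a morphism is open. Therefore the preimage of an irreducible subvariety $V\subseteq Y$ is irreducible. It is birational to $V\times\C^N$, and it is smooth if $V$ is. The following properties are immediate.
\begin{enumerate}
\item[(E1)] A composition of elementary morphisms is elementary. So is the restriction of an elementary morphism to an open set that meets every fibre.
\item[(E2)] Suppose that $Z$ is covered by open sets $Z_i$ on which $\theta$ is elementary, and that each $Z_i\cap Z_j$ meets every fibre. Then $\theta$ is elementary.
\end{enumerate}

\subsection{Known results}
If $X$ is a projective hypersurface with isolated singularities, we write $\mt(X)$ for the sum of its local Milnor numbers. We shall use the following facts.
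\begin{enumerate}
\item[(F1)] The multiplicity is constant on each stratum \cite{FP}.
\item[(F2)] The characteristic polynomial of the monodromy is constant on each stratum \cite{LR,Var}.
\item[(F3)] Let $g$ have an isolated critical point with critical value $0$, and let $g'$ be a small perturbation of $g$. The sum of the Milnor numbers of the nearby singular points of $\{g'=0\}$ is at most $\mu(g)$. If equality holds, then there is only one such point \cite{Ga,Laz,Le}.
\item[(F4)] Let $f=f_d+f_{d+1}+\cdots$ be the homogeneous decomposition of a germ in $n$ variables, and let $X=V(f_d)\subseteq\PP^{n-1}$. Suppose that $f$ is \emph{superisolated}, that is, $f_{d+1}$ vanishes at no singular point of $X$. Then $\mu(f)=(d-1)^n+\mt(X)$ \cite{LM}.
\item[(F5)] Two isolated singularities in the same number of variables are contact equivalent if and only if their Tjurina algebras are isomorphic \cite{MY}.
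\end{enumerate}

For $n,d\geq3$, let $\mathcal{H}^n_{d,\nu}$ be the set of forms $F$ of degree $d$ in $n$ variables such that $V(F)\subseteq\PP^{n-1}$ has isolated singularities and $\mt(V(F))=\nu$. By semicontinuity of $\mt$, this set is locally closed.

\section{Moduli on $\mu$-constant strata}

In this section, we introduce the objects that obstruct normal forms, and we state four ways of constructing them.

\begin{definition}
A \emph{modulus} on $\Sigma^n_\mu$ is a morphism $\theta\colon Z\to Y$ which is constant on contact orbits, where $Z$ is an open subset of $\Sigma^n_\mu$ and a union of such orbits.
\end{definition}

The requirement that $Z$ be \emph{open} is the essential one. It means that no small $\mu$-constant deformation leaves $Z$.

\subsection{Moduli coming from tangent cones}

\begin{proposition}\label{p-cone}
Let $\mathcal{C}$ be a $\mathrm{GL}_n$-invariant open subset of $\mathcal{H}^n_{d,\nu}$, and let $\mu:=(d-1)^n+\nu$. Then
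\[
Z(\mathcal{C}):=\{f\in\Sigma^n_\mu\,;\,\ini(f)\in\mathcal{C}\}
\]
is open in $\Sigma^n_\mu$ and contact invariant, and $\ini\colon Z(\mathcal{C})\to\mathcal{C}$ is elementary.
\end{proposition}

In particular, every $\mathrm{GL}_n$-invariant morphism $\mathcal{C}\to Y$ gives a modulus with the same image, and this modulus is elementary if the morphism is. Proposition \ref{p-cone} is proved in section \ref{s-cone}.

The \emph{type} of a $d$-tuple of distinct lines in $\PP^2$ is the set $T$ of triples of indices whose lines are concurrent. Let $\mathcal{R}(T)$ be the variety of $d$-tuples of type $T$, and let $\mathcal{C}(T)$ be the set of forms of degree $d$ that define the union of such a tuple. Then $\mathcal{C}(T)\subseteq\mathcal{H}^3_{d,\nu}$, where $\nu$ depends only on $T$. We call $T$ \emph{admissible} if $d\geq5$, if four of the lines are in general position, and if every line contains at least three singular points of the union.

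\begin{proposition}\label{p-arr}
The set $\mathcal{C}(T)$ is open in $\mathcal{H}^3_{d,\nu}$. If $T$ is admissible, then $Z(\mathcal{C}(T))$ is also closed in $\Sigma^3_\mu$, so that it is a union of strata.
\end{proposition}

Proposition \ref{p-arr} is proved in section \ref{s-arr}.

\subsection{Adding variables}
Let $\theta\colon Z\to Y$ be a modulus on $\Sigma^n_\nu$, where $n\geq2$, and let $d\geq3$. Denote by $\mathcal{C}_d(Z)$ the set of forms $F$ of degree $d$ in $n+1$ variables such that $V(F)\subseteq\PP^n$ has exactly one singular point, and such that a local equation $g$ at this point belongs to $Z$. Put $\theta_d(F):=\theta(g)$. By contact invariance, $\theta_d$ is well defined and $\mathrm{GL}_{n+1}$-invariant.

\begin{proposition}\label{p-up}
The set $\mathcal{C}_d(Z)$ is open in $\mathcal{H}^{n+1}_{d,\nu}$, and $\theta_d$ is a morphism. If $\theta$ is elementary and $d\geq\nu+2$, then $\theta_d$ is elementary.
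\end{proposition}

Now let $\theta\colon Z\to Y$ be a modulus on $\Sigma^c_\mu$ such that all germs in $Z$ have corank $c\geq1$. For $n\geq c$, let $Z^{[n]}$ be the set of germs $F\in\Sigma^n_\mu$ whose Tjurina algebra is isomorphic to that of some $f\in Z$, and put $\theta^{[n]}(F):=\theta(f)$. This is well defined by (F5), and $f^{[n]}\in Z^{[n]}$ for all $f\in Z$.

\begin{proposition}\label{p-stab}
The corank is constant on every stratum. The map $\theta^{[n]}\colon Z^{[n]}\to Y$ is a modulus on $\Sigma^n_\mu$ with the same image as $\theta$. It is elementary if $\theta$ is, and $Z^{[n]}$ is closed in $\Sigma^n_\mu$ if $Z$ is closed in $\Sigma^c_\mu$.
\end{proposition}

Propositions \ref{p-up} and \ref{p-stab} are proved in section \ref{s-up}.

\section{Strata without normal forms}

\subsection{Universality}
Our first result says that a modulus can take its values in any prescribed affine variety defined over $\Q$.

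\begin{theorem}\label{mt1}
Let $c\geq3$, and let $Y$ be a non-empty affine algebraic set defined by polynomials with rational coefficients. Then, for some $\mu$, there is an elementary modulus $\theta\colon Z\to Y$ on $\Sigma^c_\mu$ such that all germs in $Z$ have corank $c$. If $c=3$, then $Z$ can be chosen to be a union of strata.
\end{theorem}

Theorem \ref{mt1} is proved in section \ref{s-mt1}.

\begin{corollary}\label{cor}
Let $n\geq c\geq3$. An irreducible complex variety is stably birational to an irreducible component of a stratum of corank $c$ in $n$ variables if and only if it is stably birational to a variety defined over $\overline{\Q}$. For $c=3$, the component can be chosen to be an entire stratum, and smooth.
\end{corollary}

\begin{proof}
Since $\Sigma^n_\mu$ is defined over $\Q$, its irreducible components are defined over $\overline{\Q}$. Conversely, let $V$ be an irreducible variety defined over a number field. We may assume that it is smooth and affine. Regard it as a scheme over $\Q$, and let $Y$ be the set of its complex points. Then $V$ is a connected component of $Y$. Apply Theorem \ref{mt1} and Proposition \ref{p-stab}. The preimage of $V$ under $\theta^{[n]}$ is open in $\Sigma^n_\mu$, smooth, irreducible and birational to $V\times\C^N$. If $c=3$, it is also closed.
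\end{proof}

\subsection{Arnold's question}
We now come to the main result.

\begin{theorem}\label{mt2}
For every $c\geq3$, there are germs $f_1$ and $f_2$ in $c$ variables, of corank $c$, with the following properties for all $n\geq c$.
\begin{enumerate}
\item The stratum of $f_1^{[n]}$ has no normal form.
\item The stratum of $f_2^{[n]}$ is not holomorphically covered. If $c=3$, this stratum is smooth and irreducible.
\end{enumerate}
In particular, neither stratum has a polynomial normal form.
\end{theorem}

Theorem \ref{mt2} is proved in section \ref{s-mt2}. The germs it provides have a large multiplicity. The next result gives a more familiar example, and it shows that large multiplicity is not needed.

\begin{theorem}\label{mt3}
\begin{enumerate}
\item Let $g\geq24$ and $3d\geq2g+6$. Let $f$ be a superisolated germ in three variables whose tangent cone is an irreducible nodal curve of degree $d$ and geometric genus $g$. Then, for all $n\geq3$, the stratum of $f^{[n]}$ is not holomorphically covered.
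\item There is a stratum of multiplicity three which is not holomorphically covered.
\end{enumerate}
\end{theorem}

For $(d,g)=(18,24)$, the curve has $112$ nodes and $\mu(f)=17^3+112=5025$. Theorem \ref{mt3} is proved in section \ref{s-mt3}.

\begin{remark}
We make no claim about corank at most two, and we do not determine the smallest Milnor number for which a polynomial normal form fails to exist.
\end{remark}

\section{Proof of Proposition \ref{p-cone}}\label{s-cone}

\begin{lemma}\label{l-chi}
The Euler characteristic $\chi\big(\PP^{n-1}\setminus V(\ini(f))\big)$ is constant on every stratum.
\end{lemma}

\begin{proof}
Let $f$ have multiplicity $d$, and put $X:=V(\ini(f))$. After blowing up the origin, $f$ is locally of the form $t^d\tilde f$, where $t=0$ is the exceptional divisor $\PP^{n-1}$, and $\tilde f$ vanishes on this divisor exactly along $X$. Complete the blow-up to an embedded resolution $\pi$, without modifying $\PP^{n-1}\setminus X$. Let $S_i$ be the set of points of $\pi^{-1}(0)$ at which $f\circ\pi$ is the $i$th power of a local coordinate. By A'Campo's formula \cite{AC}, the Lefschetz number of the $d$th iterate of the monodromy $h$ is
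\[
\Lambda(h^d)=\sum_{i\mid d}i\,\chi(S_i).
\]
At a point lying over $X$, both $t$ and $\tilde f$ vanish, so such a point can belong to $S_i$ only if $i>d$. All other points of $\pi^{-1}(0)$ belong to $S_d$. Hence $\Lambda(h^d)=d\,\chi(\PP^{n-1}\setminus X)$. By (F1) and (F2), both $d$ and $\Lambda(h^d)$ are constant on the stratum.
\end{proof}

Let $K$ be a stratum that meets $Z(\mathcal{C})$. By (F1), all germs in $K$ have multiplicity $d$, so $\ini$ is a morphism on $K$. The germs $f\in K$ for which $X=V(\ini(f))$ has isolated singularities form an open subset $K'$. For these,
\[
\chi(\PP^{n-1}\setminus X)=\chi(\PP^{n-1}\setminus X_0)+(-1)^n\mt(X),
\]
where $X_0$ is a smooth hypersurface of degree $d$ (see \cite[Chap.~5, \S 4]{Di}). By Lemma \ref{l-chi}, the map $\ini$ therefore sends $K'$ into $\mathcal{H}^n_{d,\nu}$. Hence $Z(\mathcal{C})\cap K$ is open in $K$, and $Z(\mathcal{C})$ is open in $\Sigma^n_\mu$. It is contact invariant because a contact equivalence changes the initial form by an element of $\mathrm{GL}_n$.

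The set $W$ of all jets in $J^n_\mu$ with initial form in $\mathcal{C}$ is the product of $\mathcal{C}$ with an affine space. The superisolated germs are dense in each fibre of $W\to\mathcal{C}$, and they have Milnor number $\mu$ by (F4). By semicontinuity, every element of $W$ has Milnor number at least $\mu$. Thus $Z(\mathcal{C})$ is open in $W$ and meets every fibre. We conclude with (E1).

\section{Proof of Proposition \ref{p-arr}}\label{s-arr}

\subsection{Openness}
Let $X$ be a union of $d$ lines of type $T$, with singular points $p_i$ of multiplicities $m_i$. Counting pairs of lines gives
\begin{equation}\label{pairs}
\sum_i m_i(m_i-1)=d(d-1).
\end{equation}
Let $X'$ be a curve close to $X$ with $\mt(X')=\mt(X)$. By (F3), it has exactly one singular point $p_i'$ near each $p_i$, with the same Milnor number, and it has no other singular point. By (F1), the multiplicity of $X'$ at $p_i'$ is $m_i$.

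The polar curve of $X'$ with respect to a general point has degree $d-1$ and has no component in common with $X'$. It meets $X'$ at $p_i'$ with multiplicity at least $m_i(m_i-1)$. By \eqref{pairs} and B\'ezout's theorem, it passes through no smooth point of $X'$. So no tangent line at a smooth point of $X'$ contains a general point of the plane, and this means that $X'$ is a union of lines.

These lines are close to those of $X$, and we label them accordingly. Only the $m_i$ lines that correspond to lines through $p_i$ come near $p_i'$, so all of them pass through $p_i'$. Hence $X'$ has type $T$.

\subsection{Closedness}
For a union $A$ of $k\geq1$ distinct lines, put $e(A):=\chi(\PP^2\setminus A)$. Adding a line that meets $A$ in $s$ points increases $e(A)$ by $s-2$. By induction on $k$,
\begin{equation}\label{eA}
2e(A)=(k-2)(k-3)-\sum_{p}(m_p-1)(m_p-2),
\end{equation}
where $p$ runs over the singular points of $A$ and $m_p$ is the multiplicity.

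\begin{lemma}\label{l-sub}
If $A$ is of admissible type and $A'$ is a proper non-empty subarrangement, then $e(A')<e(A)$.
\end{lemma}

\begin{proof}
Suppose first that the lines of $A'$ have no common point. Add the missing lines one at a time. At each step we have $s\geq2$, and at the last step we have $s\geq3$. Hence $e(A')<e(A)$. Applied to four lines in general position, this gives $e(A)\geq2$. If now $A'$ consists of $k$ concurrent lines, then $e(A')=2-k\leq1<e(A)$.
\end{proof}

Let $f\in\Sigma^3_\mu$ be the limit of a sequence $(f_j)$ in $Z(\mathcal{C}(T))$. We may assume that all the $f_j$ lie in the stratum of $f$. Then $f$ has multiplicity $d$, and $\ini(f_j)\to\ini(f)$. Passing to a subsequence, we may also assume that each of the $d$ labelled lines of $A_j:=V(\ini(f_j))$ converges. The zero set $A$ of $\ini(f)$ is the union of the limit lines, and $e(A)=e(A_j)$ by Lemma \ref{l-chi}.

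Choose one label for each distinct limit line, and let $A_j'\subseteq A_j$ be the corresponding subarrangement. Every singular point of $A_j'$ tends to a singular point of $A$. Let $p$ be a singular point of $A$, of multiplicity $M$. The multiplicities $m_q$ of the singular points $q$ of $A_j'$ that tend to $p$ satisfy $m_q\leq M$ and $\sum_q m_q(m_q-1)=M(M-1)$. Therefore
\[
\sum_q(m_q-1)(m_q-2)=\sum_q m_q(m_q-1)\Big(1-\frac{2}{m_q}\Big)\leq(M-1)(M-2),
\]
with equality only if there is a single point $q$. By \eqref{eA} and Lemma \ref{l-sub},
\[
e(A)\leq e(A_j')\leq e(A_j).
\]
Both inequalities must be equalities. The second equality shows that the $d$ limit lines are distinct. The first then shows that no singular points merge. So $A$ has type $T$, and $f\in Z(\mathcal{C}(T))$.

\section{Proofs of Propositions \ref{p-up} and \ref{p-stab}}\label{s-up}

\subsection{Proof of Proposition \ref{p-up}}
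Let $\mathcal{N}\subseteq\mathcal{H}^{n+1}_{d,\nu}$ be the set of forms $F$ for which $V(F)$ has exactly one singular point $p(F)$. It is open by (F3). We first check that $p\colon\mathcal{N}\to\PP^n$ is a morphism.

The graph of $p$ is closed, hence proper over $\mathcal{N}$. So the set $\mathcal{N}_i$ where the coordinate $x_i$ does not vanish at $p(F)$ is open. On $\mathcal{N}_0$, put $\varphi:=F(1,x_1,\ldots,x_n)$, and consider the subscheme of $\mathcal{N}_0\times\C^n$ defined by $\varphi^\nu$ and the partial derivatives of $\varphi$. It is supported on the graph of $p$, so it is finite over $\mathcal{N}_0$. Its fibre over $F$ is the spectrum of the Milnor algebra of $\varphi$ at $p(F)$, since the $\nu$th power of the maximal ideal vanishes in that algebra. All fibres thus have length $\nu$. As $\mathcal{N}_0$ is reduced, the subscheme is flat over it. The $i$th coordinate of $p(F)$ equals $\frac1\nu\operatorname{Tr}(x_i)$, which is therefore a regular function. The other charts are treated in the same way.

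It follows that the jet of $\varphi$ at $p(F)$ defines a morphism $\mathcal{N}_0\to\Sigma^n_\nu$. The preimage of $Z$ is $\mathcal{C}_d(Z)\cap\mathcal{N}_0$. Hence $\mathcal{C}_d(Z)$ is open and $\theta_d$ is a morphism.

Now suppose that $d\geq\nu+2$. Taylor expansion at $p(F)$ identifies $\mathcal{C}_d(Z)\cap\mathcal{N}_0$ with a subset of $\C^n\times Z\times\C^M$, where the last factor records the terms of degrees $\nu+2,\ldots,d$. This subset is defined by the open condition that the hypersurface have isolated singularities and $\mt\leq\nu$. It meets every fibre over $Z$. Indeed, let $g\in Z$ be represented by a polynomial of degree at most $\nu+1$, and let $G$ be a general form of degree $d$ in $x_1,\ldots,x_n$. By Bertini's theorem, the hypersurface
\[
x_0^d\,g(x_1/x_0,\ldots,x_n/x_0)+G(x_1,\ldots,x_n)=0
\]
is smooth outside $[1:0:\cdots:0]$.

If $\theta$ is elementary, then by (E1) so is the restriction of $\theta_d$ to each $\mathcal{C}_d(Z)\cap\mathcal{N}_i$. By $\mathrm{GL}_{n+1}$-invariance, the intersection of any two of these sets meets every fibre. We conclude with (E2).

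\subsection{Proof of Proposition \ref{p-stab}}
Write the variables as $(x,w)\in\C^c\times\C^{n-c}$. Let $O\subseteq J^n_\mu$ be the open set where the Hessian with respect to $w$ is non-degenerate at the origin. For $F\in O$, let $w(x)$ be the solution of $\partial F/\partial w=0$ with $w(0)=0$, and put
\begin{equation}\label{rho}
(\rho F)(x):=F(x,w(x)).
\end{equation}
This defines a morphism $\rho\colon O\to J^c_\mu$. By the splitting lemma, $F$ is right equivalent to $(\rho F)^{[n]}$. So $F$ and $\rho F$ have the same Milnor number, the same corank and the same Tjurina algebra.

Write $F=F(x,0)+F_1$. Then $\rho F=F(x,0)+\rho F_1$. Thus $F\mapsto(\rho F,F_1)$ identifies $O$ with the product of $J^c_\mu$ and an open subset of an affine space.

A germ $F$ of corank $c$ lies in $O$ after a general linear change of coordinates. If $c\geq1$, then $\rho F$ has multiplicity at least three. By (F1), so does $\rho F'$ for all $F'\in\Sigma^n_\mu$ close to $F$, and hence $F'$ has corank $c$. As corank zero means $\mu=1$, this proves that the corank is constant on strata.

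The corank is the embedding dimension of the Tjurina algebra. So $Z^{[n]}$ consists of germs of corank $c$, and it is covered by the $\mathrm{GL}_n$-translates of $O$. By (F5), we have $Z^{[n]}\cap O=\rho^{-1}(Z)$, and $\theta^{[n]}=\theta\circ\rho$ on this set. Hence $\theta^{[n]}$ is a modulus. Any two translates of $O$ have a common point in each $\mathrm{GL}_n$-orbit of $Z^{[n]}$. By (E1) and (E2), $\theta^{[n]}$ is therefore elementary if $\theta$ is.

Finally, suppose that $Z$ is closed, and let $F\in\Sigma^n_\mu$ lie in the closure of $Z^{[n]}$. Then $F$ has corank $c$, so we may assume that $F\in O$. Its image $\rho F$ lies in the closure of $Z$ in $\Sigma^c_\mu$, and therefore $F\in Z^{[n]}$.

\section{Proof of Theorem \ref{mt1}}\label{s-mt1}

\subsection{The case $c=3$}
We use Mn\"ev's theorem in the form proved by Lafforgue \cite[Th\'eor\`eme I.14]{La}, applied to a model of $Y$ over $\mathbb{Z}$ and stated in the dual plane. It gives a type $T_0$ of $r\geq4$ distinct lines, four of which are in general position, such that $\mathcal{R}(T_0)/\mathrm{PGL}_3$ is isomorphic to an open subset of some $Y\times\C^N$ that projects onto $Y$. The four lines form a projective frame, so
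\[
\mathcal{R}(T_0)\cong\mathrm{PGL}_3\times\big(\mathcal{R}(T_0)/\mathrm{PGL}_3\big).
\]
We thus have a $\mathrm{PGL}_3$-invariant elementary morphism $\mathcal{R}(T_0)\to Y$.

The labels of the lines cannot in general be recovered from their union, so we mark them. Let $(L_1,\ldots,L_r)\in\mathcal{R}(T_0)$. On each $L_i$, choose two distinct points $q_{2i-1},q_{2i}$ that lie on none of the other lines. For $j=1,\ldots,2r$, add $r+j-1$ new lines through $q_j$. We require each new line through $q_j$ to avoid the other marked points, and to meet the other lines, outside $q_j$, only in double points. This is an open condition, and it can always be satisfied by choosing the new lines one at a time.

The type $T$ of the resulting $d$-tuple does not depend on the choices. It is admissible, and every tuple of type $T$ arises in this way. The point $q_j$ has multiplicity $r+j$, whereas all unmarked points have multiplicity at most $r$. Hence the union determines each $q_j$, and so it determines each $L_i$. In other words, the stabilizer of $T$ in the symmetric group $\mathfrak{S}_d$ is
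\[
\Gamma:=\prod_{j=1}^{2r}\mathfrak{S}_{r+j-1}.
\]

Multiplication of linear forms embeds the free quotient by $\mathfrak{S}_d$ of the variety of $d$-tuples of distinct lines into the projective space of curves of degree $d$. The preimage of $\mathcal{C}(T)/\C^*$ is the disjoint union of the sets $\mathcal{R}(T')$, where $T'$ runs over the $\mathfrak{S}_d$-orbit of $T$. Each of them is closed in this union, because all the $T'$ have the same number of triples. Therefore
\[
\mathcal{C}(T)/\C^*\cong\mathcal{R}(T)/\Gamma .
\]
A point of the right-hand side is given by the lines $L_i$, by the points $q_j$, and, for each $j$, by a form of degree $r+j-1$, up to a scalar, in the linear forms that vanish at $q_j$. So $\mathcal{R}(T)/\Gamma$ is an open subset of a tower of Zariski locally trivial projective bundles over $\mathcal{R}(T_0)$, and it meets every fibre. By (E1), the composition
\[
\mathcal{C}(T)\to\mathcal{R}(T)/\Gamma\to\mathcal{R}(T_0)\to Y
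\]
is elementary. It is also $\mathrm{GL}_3$-invariant. By Propositions \ref{p-cone} and \ref{p-arr}, it gives an elementary modulus on $Z(\mathcal{C}(T))$, and this set is a union of strata. Its elements have multiplicity $d\geq3$, hence corank $3$.

\subsection{The case $c>3$}
We argue by induction. Let $\theta\colon Z\to Y$ be an elementary modulus on $\Sigma^{c-1}_\nu$, and take $d:=\nu+2$. By Proposition \ref{p-up}, the set $\mathcal{C}_d(Z)$ is open in $\mathcal{H}^c_{d,\nu}$ and $\theta_d$ is elementary. By Proposition \ref{p-cone}, the map $\theta_d\circ\ini$ is an elementary modulus on $\Sigma^c_\mu$, where $\mu=(d-1)^c+\nu$. The germs in its domain have multiplicity $d\geq3$, hence corank $c$.

\section{Proof of Theorem \ref{mt2}}\label{s-mt2}

We need one obstruction for each of the two assertions.

\begin{lemma}\label{l-dim}
If a stratum has a normal form, then all its irreducible components have the same dimension.
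\end{lemma}

\begin{proof}
Let $\Phi\colon B\to J^n_\mu$ be a normal form for $K$, and let $G$ be the group of jets of coordinate changes. The tangent space to the orbit of $f\in K$ is the image of $\m\cdot(\partial f/\partial x_1,\ldots,\partial f/\partial x_n)$, which has codimension $\mu-1$ in $J^n_\mu$. So all orbits in $K$ have the same dimension $o$.

Let $K_0$ be the set of smooth points of $K$ that lie on a given irreducible component. It is open in $K$ and $G$-invariant. Put $a:=\dim K_0-o$. It suffices to show that $\dim_{\mathbb{R}}B=2a$.

By conditions (1) and (3) of Definition \ref{def-nf}, $\Phi$ maps some non-empty classically open subset of $B$ into $K_0$. The orbits form a regular foliation of $K_0$. Locally, they are thus given by the fibres of a submersion $\pi$ to $\C^a$. By condition (2), the fibres of $\pi\circ\Phi$ are finite. The constant rank theorem, applied at a point of maximal rank, gives $\dim_{\mathbb{R}}B\leq2a$.

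For the opposite inequality, consider the map $\Psi(g,b):=g\cdot\Phi(b)$ on $G\times B$. By condition (1), its image contains $K_0$. At each point of $\Psi^{-1}(K_0)$, its real rank is at most $2o+\dim_{\mathbb{R}}B$. Compose $\Psi$ with a local smooth retraction of $J^n_\mu$ onto $K_0$. If $\dim_{\mathbb{R}}B<2a$, then all points of an open piece of $K_0$ are critical values of this composition. This contradicts Sard's theorem.
\end{proof}

\begin{lemma}\label{l-gt}
Let $\theta\colon Z\to Y$ be a modulus, where $Y$ is an irreducible variety of positive dimension which is birational to a projective manifold of general type. If $K$ is a stratum such that $\theta(Z\cap K)$ is dense in $Y$, then $K$ is not holomorphically covered.
\end{lemma}

\begin{proof}
Shrinking $Y$ and $Z$, we may assume that $Y$ is an open subset of a projective manifold $\overline Y$ of general type. Let $\Phi\colon\C^m\to J^n_\mu$ be a holomorphic map that satisfies condition (3) of Definition \ref{def-nf}. Its image lies in the closure $\overline K$, and hence in one irreducible component of $\overline K$.

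Since $Z\cap K$ is open in $\overline K$, the set $\Omega:=\Phi^{-1}(Z\cap K)$ is either empty or the complement of a proper analytic subset. In the latter case, $\theta\circ\Phi$ is holomorphic on $\Omega$. It is a meromorphic map from $\C^m$ to $\overline Y$, because $\theta$ is rational. By a theorem of Kobayashi and Ochiai \cite{KO}, a meromorphic map from $\C^m$ to a projective manifold of general type and of positive dimension is nowhere a submersion. By Sard's theorem, $\theta(\Phi(\Omega))$ has measure zero.

If $\Phi$ meets a contact orbit in $Z\cap K$, then the value of $\theta$ on this orbit belongs to $\theta(\Phi(\Omega))$. But $\theta(Z\cap K)$ is constructible and dense, so it is not a countable union of sets of measure zero.
\end{proof}

To prove (1), apply Theorem \ref{mt1} to $Y=\{xz=yz=0\}\subseteq\C^3$, the union of a plane and a line, and take any $f_1\in Z$. By Proposition \ref{p-stab}, the modulus $\theta^{[n]}$ is elementary. So $Z^{[n]}$ has two irreducible components, which meet and whose dimensions differ by one. Being connected and open in $\Sigma^n_\mu$, it is an open subset of the stratum of $f_1^{[n]}$. By Lemma \ref{l-dim}, this stratum has no normal form.

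To prove (2), apply Theorem \ref{mt1} to the smooth curve $Y=\{y^2=x^5+1\}$, which has genus two, and take any $f_2\in Z$. Then $Z^{[n]}$ is smooth and irreducible. It lies in the stratum of $f_2^{[n]}$, and it is equal to this stratum if $c=3$. Since $\theta^{[n]}$ maps it onto $Y$, we conclude with Lemma \ref{l-gt}.

\section{Proof of Theorem \ref{mt3}}\label{s-mt3}

\subsection{Nodal tangent cones}
Put $\delta:=\frac12(d-1)(d-2)-g$. Let $\mathcal{V}$ be the set of forms of degree $d$ that define an irreducible plane curve with exactly $\delta$ nodes and no other singularity. Irreducibility is an open condition, so (F3) shows that $\mathcal{V}$ is open in $\mathcal{H}^3_{d,\delta}$. By Harris's theorem \cite{Ha}, $\mathcal{V}$ is irreducible.

Normalization gives a $\mathrm{GL}_3$-invariant morphism from $\mathcal{V}$ to the moduli space $\mathcal{M}_g$ of curves. It is dominant because the Brill--Noether number $3d-2g-6$ is non-negative \cite{EH1,Se}. For $g\geq24$, the variety $\mathcal{M}_g$ is of general type \cite{HM,EH2}.

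By Propositions \ref{p-cone} and \ref{p-stab}, we obtain dominant moduli $Z(\mathcal{V})^{[n]}\to\mathcal{M}_g$ whose domains are irreducible. By (F4), the germ $f$ belongs to $Z(\mathcal{V})$. Assertion (1) now follows from Lemma \ref{l-gt}.

\subsection{Multiplicity three}
We keep this notation, with $(d,g)=(19,24)$, and we write $d=3e+1$, where $e=6$. The following lemma realizes the germs above as singular points of cubic hypersurfaces. Lowering the degree by means of auxiliary multipliers is a standard device (see, for instance, \cite{St}). The point here is to create no other singularity, even at infinity.

\begin{lemma}\label{l-cubic}
There is an integer $n$ with the following property. For every superisolated polynomial $f=f_d+f_{d+1}$ in $x=(x_1,x_2,x_3)$, there is a cubic polynomial $P(x,w)$ in $n$ variables such that:
\begin{enumerate}
\item the Hessian of $P$ with respect to $w$ is non-degenerate at the origin and, in the notation \eqref{rho}, $\rho P\equiv f$ modulo $\m^{d+2}$;
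\item the closure of $\{P=0\}$ in $\PP^n$ is singular only at the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $a\in\mathbb{N}^3$ with $1\leq|a|\leq2e$, take a variable $v_a$ of weight $|a|$. The three variables of weight one are $x_1,x_2,x_3$. For $|a|\geq2$, take a further variable $u_a$ of weight $d-|a|$, and fix a decomposition $a=a'+a''$ into non-zero terms, with $a'=a''$ whenever $a\in2\mathbb{N}^3$. Let $w$ be the collection of the $u_a$ and $v_a$ with $|a|\geq2$. Call a variable \emph{heavy} if its weight is at least $e+1$. All the $u_a$ are heavy.

Since $d+1\leq4e$, there are quadratic forms $Q_d(v)$ and $Q_{d+1}(v)$, of weights $d$ and $d+1$, which become $f_d$ and $f_{d+1}$ under the substitution $v_a=x^a$. Put
\[
P:=Q_d+Q_{d+1}+\sum_{|a|\geq2}u_a(v_a-v_{a'}v_{a''})+R,
\]
where $R$ is a general cubic form in the heavy variables. All terms of $R$ have weight at least $3e+3=d+2$.

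We first prove (1). Multiply each variable by $t$ raised to its weight, and divide $P$ by $t^d$. The result is
\[
P_t=Q_d+tQ_{d+1}+\sum_{|a|\geq2}u_a(v_a-v_{a'}v_{a''})+t^2R_t,
\]
where $R_t$ is polynomial in $t$. Fix $x$, and omit the last term for the moment. The equations $\partial P_t/\partial u_a=0$ give $v_a=x^a$, and the remaining equations then determine $u$. The Hessian with respect to $w=(u,v)$ has the block form
\[
\begin{pmatrix}0&A\\ {}^t\!A&*\end{pmatrix},
\]
where $A$ is unitriangular. So there is a unique critical point in $w$, it is non-degenerate, and the critical value is $f_d(x)+tf_{d+1}(x)$. Taking $x=0$ gives the first assertion of (1), since $R$ does not contribute to the Hessian at the origin.

By the implicit function theorem, restoring the term $t^2R_t$ changes the critical value by $O(t^2)$. In the original variables, the critical point tends to the origin as $t\to0$, so it is the one that defines $(\rho P)(tx)$. Hence
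\[
(\rho P)(tx)=t^df_d(x)+t^{d+1}f_{d+1}(x)+O(t^{d+2}).
\]

We now prove (2). Let $x_0$ be the homogenizing variable. By Bertini's theorem, all heavy variables vanish at any singular point of the projective closure. At such a point the derivatives of $R$ vanish too, so differentiating with respect to $u_a$ gives
\[
x_0v_a=v_{a'}v_{a''}\qquad(2\leq|a|\leq2e).
\]
If $x_0=1$, then $v_a=x^a$ for all $a$. As the variables of weight $2e$ are heavy, we get $x=0$, and the point is the origin. If $x_0=0$, then taking $a=2b$ gives $v_b=0$ for all $b$ with $|b|\leq e$. All coordinates then vanish, which is impossible.
\end{proof}

Every form $f_d\in\mathcal{V}$ is the initial form of some superisolated polynomial $f_d+f_{d+1}$. Let $P$ be given by Lemma \ref{l-cubic}. Then $\rho P$ is superisolated with initial form $f_d$, so $P\in Z(\mathcal{V})^{[n]}$. The homogenization of $P$ thus belongs to
\[
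\mathcal{C}:=\mathcal{C}_3\big(Z(\mathcal{V})^{[n]}\big),
\]
and its image in $\mathcal{M}_{24}$ is that of $f_d$. Hence the morphism $\mathcal{C}\to\mathcal{M}_{24}$ of Proposition \ref{p-up} is dominant.

By Proposition \ref{p-cone}, it gives a dominant modulus $Z(\mathcal{C})\to\mathcal{M}_{24}$, and all germs in $Z(\mathcal{C})$ have multiplicity three. Only finitely many strata meet $Z(\mathcal{C})$, so one of them, say $K$, is such that $Z(\mathcal{C})\cap K$ has dense image. By (F1), the stratum $K$ has multiplicity three. By Lemma \ref{l-gt}, it is not holomorphically covered. This proves assertion (2).

\end{document}
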